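\documentclass[12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\MA}{\operatorname{MA}}

\title[Conical cscK metrics along very general divisors]{Conical constant scalar curvature K\"ahler metrics along very general divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

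\begin{document}

\begin{abstract}
We prove a form of Donaldson's conjecture on cone angles for arbitrary polarized manifolds. Along a very general divisor of degree $m\geq 2$ with ample log canonical class, a constant scalar curvature K\"ahler metric of a given cone angle at least $2\pi/m$ exists if and only if the corresponding smooth twisted metric exists.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety with an ample line bundle $L$, and let $D$ be a smooth ample divisor. For $0<a<1$, a conical constant scalar curvature K\"ahler (cscK) metric of angle $2\pi(1-a)$ is a K\"ahler metric $\omega\in c_1(L)$ with cone singularities of this angle along $D$, in the sense of \cite{Zhe}, such that
\begin{equation}\label{conical}
\mathrm{Scal}(\omega)=\text{constant}\quad\text{on } X\setminus D.
\end{equation}
Its Ricci current contains the term $a[D]$. Replacing $[D]$ by a K\"ahler form $\rho\in c_1(D)$ gives the twisted equation
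\begin{equation}\label{twisted}
\mathrm{Scal}(\omega)-a\operatorname{tr}_\omega\rho=\text{constant}
\end{equation}
for a smooth K\"ahler metric $\omega\in c_1(L)$. This is Chen's continuity path (\cite{Chen}). We ask whether the two equations are solvable for the same values of $a$.

The question comes from the Fano case. Let $L=-K_X$, $D\in|-mK_X|$ and $a=(1-\lambda)/m$. The two equations then become
\begin{equation}\label{KE}
\mathrm{Ric}(\omega)=\lambda\omega+\tfrac{1-\lambda}{m}[D],\qquad
\mathrm{Ric}(\omega)=\lambda\omega+\tfrac{1-\lambda}{m}\rho.
\end{equation}
Let $R(X,D)$ and $R(X)$ be the suprema of the numbers $\lambda\in(0,1)$ for which the first and the second, respectively, can be solved. Donaldson conjectured that they agree for $m=1$ (\cite[Conjecture~1]{Don}), and Sz\'ekelyhidi found counterexamples (\cite{Sze}). Jeong and Park then determined the discrepancy on the blowups $S_1$ and $S_2$ of $\mathbb{P}^2$ at one and two points, where $R(S_1)=\frac67$ and $R(S_2)=\frac{21}{25}$.

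\begin{theorem}[{\cite[Main Theorem]{JP}}]\label{JP}
For a smooth anticanonical curve $D$, the number $R(S_1,D)$ is $\frac34$ or $\frac45$, and $R(S_2,D)$ is $\frac79$ or $\frac{21}{25}$. The larger value occurs for general $D$.
\end{theorem}

Divisors of large degree behave better. Song and Wang approximated $R(X)$ by letting $m$ grow (\cite{SW}). Liu, Xu and Zhuang showed that $R(X,D)=R(X)$ when $D$ is general and $m$ is sufficiently divisible (\cite[Theorem~1.8]{LXZ}). Their proof rests on the minimal model program for Fano varieties. For other polarizations, there is the following existence result.

\begin{theorem}[{\cite[Theorem~5.2]{AHZ}}]
Equation \eqref{conical} is solvable for a general $D\in|mL|$ once $m$ exceeds a bound depending on $X$, $L$ and $a$.
\end{theorem}

Related results on branched covers were obtained by Arezzo, Della Vedova and Shi (\cite{ADS}) and by Dervan and Papazachariou (\cite{DP}). These give sufficient conditions, which hold when the branch divisor is positive enough.

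We prove that the two equations are equivalent on every polarized manifold, starting from degree two.

\begin{mainthm*}
Let $H$ be an ample and globally generated line bundle on $X$, and let $m\geq2$ be an integer such that $K_X+mH$ is ample. Let $D\in|mH|$ be very general. Then, for every ample line bundle $L$ and every
\[
0<a\leq 1-\frac1m,
\]
equation \eqref{conical} has a solution in $c_1(L)$ if and only if equation \eqref{twisted} does.
\end{mainthm*}

The statement fails for special smooth divisors of every degree (\cite[Theorem~5]{Sze}). Its counterpart for semistability, Theorem~\ref{thm1}, needs no hypothesis on $K_X+mH$, and there $1-\frac1m$ is the best bound that is independent of the dimension. The endpoint is the coefficient attached to a cyclic cover of degree $m$, so we also obtain smooth cscK metrics.

\begin{corollary}\label{covers}
In the setting of the Main Theorem, let $\pi\colon Y\to X$ be the cyclic cover of degree $m$ branched along $D$. If \eqref{twisted} is solvable for $a=1-\frac1m$, then $c_1(\pi^*L)$ contains a cscK metric. In particular, this holds if $c_1(L)$ contains a cscK metric and is proportional to $c_1(H)$.
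\end{corollary}

For the anticanonical polarization, the Main Theorem specializes as follows.

\begin{corollary}\label{fano}
If $X$ is a Fano manifold and $-K_X$ is globally generated, then $R(X,D)=R(X)$ for every $m\geq2$ and a very general $D\in|-mK_X|$.
\end{corollary}

The heart of the proof is algebraic, and it uses neither optimal degenerations nor finite generation. As in the Grauert--M\"ulich theorem, we differentiate a destabilizing filtration with respect to the coefficients of $D$. We replace it by the midpoint between itself and an infinitesimal translate, and continue until it no longer sees $D$. The control of midpoints by the summation formula for multiplier ideals is an idea from \cite{XZ,Zhu,BLXZ}. The additional ingredient is that differentiating in the direction of an $m$-th power lowers log discrepancies by enough to pay for the coefficient $1-\frac1m$. The quantity that we follow is a finite-dimensional analogue of the quantized K-energy of Darvas and Zhang (\cite{DZ}).

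\section{Constant scalar curvature, divisorial stability and $\beta$-invariant}

Put $n=\dim X$. Valuations are real, trivial on $\C$, and have finite log discrepancy $A(v)$ in the sense of \cite{JM}. A valuation is divisorial if it is $c\ord_E$ for a prime divisor $E$ over $X$ and $c\in\Q_{\geq0}$. This includes the trivial valuation.

A \emph{norm} on a complex vector space is a function $\chi$ with values in $\R\cup\{+\infty\}$, infinite exactly at $0$, such that $\chi(cf)=\chi(f)$ for $c\in\C^*$ and $\chi(f+f')\geq\min\{\chi(f),\chi(f')\}$. In finite dimension it is diagonal in some basis, which means that
\[
\chi\Big(\sum c_ie_i\Big)=\min_{c_i\neq0}\chi(e_i).
\]
We call the numbers $\chi(e_i)$ its weights and denote their mean by $E(\chi)$. If $\chi\leq\chi'$, then $E(\chi)\leq E(\chi')$.

Let $v=(v_i)$ be a finite family of divisorial valuations, $t=(t_i)$ a family of real numbers, and $P$ an ample $\Q$-line bundle. For divisible $k$, define a norm on $H^0(X,kP)$ and its asymptotic mean by
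\[
\chi_{kP}(v,t)=\min_i\,(v_i+kt_i),\qquad S_P(v,t)=\lim_{k\to\infty}\frac1kE\big(\chi_{kP}(v,t)\big).
\]
The function $S_P(v,\cdot)$ is concave and nondecreasing, and it commutes with adding the same constant to all $t_i$. A \emph{divisorial measure} is a probability measure $\mu=\sum\mu_i\delta_{v_i}$. Its energy is
\begin{equation}\label{energy}
\|\mu\|_P=\sup_t\Big\{S_P(v,t)-\sum\mu_it_i\Big\}.
\end{equation}
We refer to \cite{BJ23} for these facts.

\begin{theorem}[{\cite[Section~2]{BJ23}}]\label{C1}
The energy $\|\mu\|_P$ depends only on the numerical class of $P$. It extends to a $C^1$ function on the ample cone, homogeneous of degree one. For fixed $L$ and $\theta\in N^1(X)_\R$, its directional derivative satisfies
\[
\big|\nabla_\theta\|\mu\|_L\big|\leq C\|\mu\|_L,\qquad
\|\mu\|_{L+s\theta}=\|\mu\|_L+s\nabla_\theta\|\mu\|_L+o(s)\|\mu\|_L,
\]
where $C$ and $o(s)$ are uniform in $\mu$.
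\end{theorem}

\begin{definition}
For $0\leq a<1$ and $\theta\in N^1(X)_\R$, put
\[
\beta_{a,\theta}(\mu)=\int\big(A(v)-a\,v(D)\big)\,d\mu(v)+\nabla_\theta\|\mu\|_L.
\]
We write $\beta_{a,\theta}\geq0$ if this is nonnegative for all divisorial measures. We call $\beta_{a,\theta}$ uniformly positive if $\beta_{a,\theta}(\mu)\geq\delta\|\mu\|_L$ for some $\delta>0$ and all such $\mu$.
\end{definition}

For $\theta=K_X+aD$, these two conditions are divisorial semistability and divisorial stability of the polarized pair $(X,aD)$. The same conditions on $\beta_{0,\theta}$ are their twisted versions. Each inequality extends from divisorial measures to all measures of finite energy (\cite{BJ23}).

On the analytic side, let $\mathcal{E}^1$ be the space of potentials of finite energy in $c_1(L)$. Let $\cM_{a\rho}$ be the twisted K-energy, whose critical points solve \eqref{twisted}. Write $D=\{g=0\}$ and choose a Hermitian metric of curvature $\rho$. Up to a constant, the log K-energy is
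\begin{equation}\label{logK}
\cM_{aD}(u)=\cM_{a\rho}(u)+a\int_X\log|g|^2\,\MA(u).
\end{equation}
In particular, $\cM_{aD}\leq\cM_{a\rho}+C$. A functional is coercive if it dominates $\delta J-C$ for some $\delta>0$, where $J$ is Aubin's functional.

\begin{theorem}[{\cite[Section~4]{CC}, \cite[Theorem~1.2]{Zhe}}]\label{existence}
Let $0<a<1$. Equation \eqref{twisted} is solvable if and only if $\cM_{a\rho}$ is coercive. If no nonzero holomorphic vector field is tangent to $D$, then \eqref{conical} is solvable if and only if $\cM_{aD}$ is coercive.
\end{theorem}

A geodesic ray in $\mathcal{E}^1$ determines a non-Archimedean potential $\varphi$. Every divisorial measure equals $\MA(\varphi)$ for the potential of a maximal ray, and along a maximal ray the slope of $J$ is comparable to $\|\MA(\varphi)\|_L$ (\cite{BBJ,BJ23}).

\begin{theorem}[{\cite{Li}, \cite[Theorem~C]{BJ25}}]\label{slope}
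Let $a\geq0$. Along a geodesic ray that starts at a potential of finite K-energy, the slope of $\cM_{a\rho}$ is $\beta_{0,K_X+aD}(\MA(\varphi))$ if the ray is maximal, and $+\infty$ otherwise.
\end{theorem}

\begin{proposition}\label{analytic}
Let $D\in|mH|$ be smooth, $0<a\leq1-\frac1m$, and $\theta=K_X+aD$.
\begin{enumerate}
\item If $\cM_{a\rho}$ is coercive, then $\beta_{0,\theta}$ is uniformly positive.
\item If $\beta_{a,\theta}$ is uniformly positive, then $\cM_{aD}$ is coercive.
\end{enumerate}
\end{proposition}

\begin{proof}
The first statement follows from Theorem~\ref{slope} by taking slopes.

For the second, recall that $\cM_{aD}$ is lower semicontinuous and geodesically convex (\cite{BDL}). Since $|g|^{-2a}\in L^p$ for some $p>1$, its entropy term dominates a positive multiple of the ordinary entropy, up to a constant. If $\cM_{aD}$ is not coercive, the compactness argument of \cite[Section~2]{BBJ} gives a geodesic ray along which $J$ has positive slope and $\cM_{aD}$ is bounded above. The ordinary entropy grows at most linearly along this ray. So the ray is maximal by Theorem~\ref{slope}. Let $\varphi$ be its potential.

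Put $a_m=1-\frac1m$, and let $\pi\colon Y\to X$ be the cyclic cover of degree $m$ branched along $D$. Since $K_Y=\pi^*(K_X+a_mD)$, the K-energy of $Y$ restricts to $\cM_{a_mD}$ on pulled-back potentials. Likewise, its non-Archimedean version takes the value $\beta_{a_m,K_X+a_mD}(\MA(\varphi))$ at $\pi^*\varphi$ (see \cite{DP}). By \eqref{logK}, the functional $\cM_{aD}$ is a convex combination of the K-energy of $X$ and $\cM_{a_mD}$. Applying Theorem~\ref{slope} without twisting on $X$ and on $Y$, we see that its slope is at least $\beta_{a,\theta}(\MA(\varphi))>0$. This is a contradiction.
\end{proof}

We need two algebraic tools. The first is a version, for several valuations, of the uniform approximation results in \cite{BlJ,BL}.

\begin{lemma}\label{uniform}
Fix an ample $\Q$-line bundle $P$ and $C,\eta>0$. For all sufficiently large and divisible $k$, the following holds. If $v=(v_i)$ is any finite family of divisorial valuations with $v_1$ trivial, and if $t_i\geq0$ and $t_1\leq C$, then
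\[
\frac1kE\big(\chi_{kP}(v,t)\big)-\eta\leq S_P(v,t)\leq\frac1kE\big(\chi_{kP}(v,t')\big)+\eta,
\]
where $t_i'=t_i+\eta A(v_i)$.
\end{lemma}

\begin{proof}
Since $0\leq S_P(v,t)\leq C$, the first inequality follows from \cite[Corollary~2.10]{BlJ}. For the second, let $V^\lambda_\bullet$ be the graded linear series $V_l^\lambda=\{\chi_{lP}(v,t)\geq l\lambda\}$. Then
\[
S_P(v,t)=\frac1{P^n}\int_0^C\vol(V_\bullet^\lambda)\,d\lambda.
\]
Fix a divisible $p\geq1/\eta$. For $\lambda$ with $\vol(V_\bullet^\lambda)>0$, let $\cJ$ be the asymptotic multiplier ideal of $V_\bullet^\lambda$ with exponent $p$. It satisfies $v_i(\cJ)\geq p(\lambda-t_i)-A(v_i)$.

By uniform global generation (\cite[Chapter~11]{Laz}), there is $p_0$, depending only on $(X,P)$, such that
\[
U=H^0\big(X,\cO((p+p_0)P)\otimes\cJ\big)
\]
has base ideal $\cJ$ and maps $X$ birationally onto its image. The degree $d$ of the image is at most $d_*=(p+p_0)^nP^n$. By subadditivity, the base ideal of $V^\lambda_{pl}$ lies in $\cJ^l$, so $d\geq p^n\vol(V_\bullet^\lambda)$. Projecting the image birationally onto a hypersurface shows that, for $l\geq d_*$, the products of $l$ elements of $U$ span a space of dimension at least $d(l-d_*)^n/n!$.

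For $k=l(p+p_0)$, we have $\chi_{kP}(v,t')\geq lp\lambda$ on this space. Integration in $\lambda$ gives
\[
\frac1kE\big(\chi_{kP}(v,t')\big)\geq\Big(\frac p{p+p_0}\Big)^{n+1}\big(1-o(1)\big)S_P(v,t)
\]
as $l\to\infty$, uniformly in $(v,t)$. It remains to take $p$ large and then $l$ large.
\end{proof}

The second tool concerns a normal affine variety $W$. For a rational top form $\Omega$ and a valuation $u$, let $u(\Omega)$ denote its logarithmic order. For $u=\ord_E$, this is one plus the order of vanishing of $\Omega$ along $E$. Let $\mathfrak q$ be a formal product of nonzero ideals with nonnegative rational exponents. The multiplier module $\cJ(\mathfrak q)$ consists of the forms $\Omega$ with $u(\Omega)>u(\mathfrak q)$ for all nontrivial valuations $u$ centered on $W$. Membership can be tested on the prime divisors of one log resolution of $\mathfrak q$. The next lemma is the summation formula of Musta\c{t}\u{a} and Takagi (\cite{Mus,Tak}). We include the proof because $W$ need not be $\Q$-Gorenstein.

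\begin{lemma}\label{summation}
For rational $t>0$, the module $\cJ((\mathfrak a_1+\dots+\mathfrak a_p)^t\mathfrak q)$ is contained in the sum of the modules $\cJ(\mathfrak a_1^{t_1}\cdots\mathfrak a_p^{t_p}\mathfrak q)$ with $t_i\geq0$ and $\sum t_i=t$.
\end{lemma}

\begin{proof}
By induction we may take $p=2$. On a log resolution $W'$, let $G_1,G_2,G,Q$ be the divisors of $\mathfrak a_1,\mathfrak a_2,\mathfrak a_1+\mathfrak a_2,\mathfrak q$. Put $B=K_{W'}-\lfloor tG+Q\rfloor$. As $x$ runs from $0$ to $t$, the divisor
\[
K_{W'}-\lfloor xG_1+(t-x)G_2+Q\rfloor
\]
takes successive values $B_0,\dots,B_l$. Consecutive values are comparable, by semicontinuity of the floor function. The supports of $G_1-G$ and $G_2-G$ are disjoint. Hence the $B_i$ form, locally on $W'$, a monotone sequence with largest term $B$. This gives an exact sequence
\[
0\to\bigoplus_{i=1}^l\cO(\min\{B_{i-1},B_i\})\to\bigoplus_{i=0}^l\cO(B_i)\to\cO(B)\to0.
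\]
The left-hand term has no $H^1$, by relative Kawamata--Viehweg vanishing. So the right-hand map is surjective on global sections.
\end{proof}

\section{Very general divisors}\label{general}

From now on, $H$ is ample and globally generated, and $m\geq2$. Choose finitely many sections $h_i\in H^0(X,H)$, $i\in I$, with no common zero and with linearly independent $m$-th powers. Complete these powers to a basis of $H^0(X,mH)$. Choose a countable field of definition for $X$, $H$, these sections, and line bundles representing all N\'eron--Severi classes. We call $D=\{g=0\}$ \emph{very general} if the coordinates of $g$ are algebraically independent over this field. Such a divisor is smooth.

Let $\Bbbk$ be the field obtained by adjoining the coordinates other than those of the $h_i^m$. Then
\[
g=g_0+\sum_{i\in I}y_ih_i^m,
\]
where $g_0$ is defined over $\Bbbk$ and the $y_i\in\C$ are algebraically independent over $\Bbbk$. Completing the $y_i$ to a transcendence basis gives commuting derivations $\partial_i=\partial/\partial y_i$ of $\C$ over $\Bbbk$. They act on the sections of every line bundle defined over $\Bbbk$, and
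\[
\partial_ig=h_i^m,\qquad\partial_ih_l=0.
\]

We deduce the Main Theorem from the following two statements. In both, $D\in|mH|$ is very general and $L$ is any ample line bundle.

\begin{theorem}\label{thm1}
Let $0\leq a\leq1-\frac1m$, and suppose that $\theta-K_X-aD$ is nef. Then $\beta_{a,\theta}\geq0$ if and only if $\beta_{0,\theta}\geq0$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $0<a\leq1-\frac1m$ and $\theta=K_X+aD$. Suppose that $K_X+D$ is ample. Then $\beta_{a,\theta}$ is uniformly positive if and only if $\beta_{0,\theta}$ is.
\end{theorem}

To see that the bound in Theorem~\ref{thm1} is optimal, take $X=\mathbb{P}^n$, $L=H=\cO(1)$ and $\theta=K_X+aD$. The Fubini--Study metric solves \eqref{twisted} for a suitable $\rho$, so $\beta_{0,\theta}\geq0$. On the other hand,
\[
\beta_{a,\theta}(\delta_{\ord_D})=1-a-\frac{n+1-am}{m(n+1)},
\]
which is negative for $a>(1-\frac1m)(1+\frac1n)$.

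\begin{proof}[Proof of the Main Theorem]
Since $K_X+D$ is ample, no nonzero holomorphic vector field is tangent to $D$. By Theorem~\ref{existence}, we must show that $\cM_{aD}$ is coercive if and only if $\cM_{a\rho}$ is. One implication follows from \eqref{logK}. For the other, apply Proposition~\ref{analytic}(1), then Theorem~\ref{thm2}, and then Proposition~\ref{analytic}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{covers}]
We have just seen that $\cM_{(1-1/m)D}$ is coercive. Thus the K-energy of $Y$ is coercive on the potentials invariant under the covering group. It follows that $Y$ has an invariant cscK metric (\cite[Theorems~B and~C]{BJ25}; see also \cite{ADS}). For the last statement, note that a cscK metric $\omega$ solves \eqref{twisted} when $\rho$ is a multiple of $\omega$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fano}]
Take $L=H=-K_X$ and $a=(1-\lambda)/m$ with $0<\lambda<R(X)$. The second equation in \eqref{KE} is solvable, and its trace is \eqref{twisted}. Hence $\cM_{aD}$ is coercive, and the first equation in \eqref{KE} is solvable by \cite{JMR}. The opposite inequality $R(X,D)\leq R(X)$ is known (\cite{SW,Sze}).
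\end{proof}

\section{Proofs}

Since $\beta_{a,\theta}\leq\beta_{0,\theta}$, only one implication in each theorem needs proof. We may assume that $L$ is defined over $\Bbbk$.

\subsection{Proof of Theorem~\ref{thm1}}

Assume that $\beta_{0,\theta}\geq0$. For $\delta>0$ we have $\beta_{0,\theta+\delta L}(\mu)\geq\delta\|\mu\|_L$. By Theorem~\ref{C1}, the assumption therefore holds for all classes near $\theta+\delta L$. The conclusion is closed in $(a,\theta)$. So we may assume that
\[
\theta=K_X+amH+bB,
\]
where $a$ and $b$ are positive rational numbers and $B$ is a very ample line bundle defined over $\Bbbk$.

We first work at a fixed level. Choose $k$ and $j\geq2$ such that $\cL=kL$ is very ample, $jam$ and $jb$ are integers, and $\cL+j\theta-K_X$ is ample. A \emph{degree} is a formal sum $d=d_1\cL+d_2K_X+d_3H+d_4B$ with nonnegative integer coefficients. Put $|d|=\sum d_l$ and
\[
R=\bigoplus_dR_d,\qquad R_d=H^0(X,d),\qquad d_0=\cL+jK_X+jamH+jbB.
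\]

Fix $C_0,r_0>0$. A \emph{state} $(\chi,\mathbf r)$ consists of a norm $\chi$ on $R_\cL$ with weights in $[0,kC_0]$ and numbers $r_i\in[0,r_0]$, $i\in I$, such that
\[
\chi(\partial_if)\geq\chi(f)-r_i\qquad\text{for all }f\in R_\cL.
\]
For a state and a valuation $v$, define
\begin{gather*}
\phi_\chi(v)=\max_{f\neq0}\big(\chi(f)-v(f)\big),\qquad
w_{\mathbf r}(v)=\min\Big\{v(g),\ \min_i\big(mv(h_i)+r_i\big)\Big\},\\
c_v(d)=d_1\phi_\chi(v)+d_2A(v)-\frac{d_3}{m}w_{\mathbf r}(v).
\end{gather*}
The maximum is attained on any basis in which $\chi$ is diagonal. We have $0\leq\phi_\chi\leq kC_0$ and $0\leq w_{\mathbf r}\leq\max r_i$. Thus
\begin{equation}\label{defN}
N(f)=N_{\chi,\mathbf r}(f)=\inf_v\big(v(f)+c_v(d)\big),\qquad f\in R_d,
\end{equation}
is a norm on each $R_d$. The infimum may be restricted to divisorial valuations, as one sees by retracting $v$ to a log resolution of the finitely many sections involved. We have $N(ff')\geq N(f)+N(f')$, and
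\begin{equation}\label{basic}
N\geq\chi\ \text{ on }R_\cL,\qquad N\geq0\ \text{ on }R_B,\qquad N(g)\geq0,\qquad N(h_i)\geq-\frac{r_i}m.
\end{equation}
We will decrease $\mathbf r$ to zero without increasing
\[
\Phi(\chi,\mathbf r)=E\big(N_{\chi,\mathbf r}|_{R_{d_0}}\big)-E(\chi)+\sum_ir_i.
\]
When $\mathbf r=0$, the function $w_{\mathbf r}$ vanishes and $D$ disappears from \eqref{defN}.

In Lemmas~\ref{translate}--\ref{step}, we fix a state and an index $i$ with $r_i>0$. We write $\partial=\partial_i$, $h=h_i$ and $r=r_i$. Let $\tau$ be the coordinate on $\mathbb{A}^1$, and let $\sigma=\exp(-\tau\partial)$ act on Laurent series in $\tau$. Given a divisorial valuation $v$ and $r'>0$, define two valuations on $X\times\mathbb{A}^1$ by
\[
v^0\Big(\sum f_p\tau^p\Big)=\min_p\big(v(f_p)+pr'\big),\qquad v^1=v^0\circ\sigma.
\]
We will use the standard inequality
\begin{equation}\label{restrict}
A(u|_X)\leq A(u)-u(\tau)
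\end{equation}
for valuations $u$ centered on $X\times\mathbb{A}^1$. Its right-hand side vanishes only for multiples of $\ord_{\tau=0}$.

\begin{lemma}\label{translate}
We have $A(v^l)\leq A(v)+r'$ for $l=0,1$. Moreover, $N(\partial f)\geq N(f)-r$ for every homogeneous $f\in R$.
\end{lemma}

\begin{proof}
On the regular excellent scheme $X\times\operatorname{Spec}\C[[\tau]]$, the valuation $v^0$ is quasi-monomial with log discrepancy $A(v)+r'$. The same holds for $v^1$, because $\sigma$ defines an automorphism of this scheme. Pushing forward by the regular morphism to $X\times\mathbb{A}^1$ does not increase log discrepancies (\cite[Proposition~5.13]{JM}). This proves the first statement.

Now take $r'=r$ and put $\hat v=v^1|_X$, so that $\hat v(f)=\min_p(v(\partial^pf)+pr)$. By \eqref{restrict}, we have $A(\hat v)\leq A(v)$. The definition of a state gives $\phi_\chi(\hat v)\leq\phi_\chi(v)$. Since $\partial g=h^m$ and $\partial h_l=0$, we also have $w_{\mathbf r}(\hat v)=w_{\mathbf r}(v)$. Therefore
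\[
N(f)\leq\hat v(f)+c_{\hat v}(d)\leq v(\partial f)+r+c_v(d),
\]
and we take the infimum over $v$.
\end{proof}

Next we construct the midpoint. Let $\psi$ be a norm on a space $V=R_d$ with $\psi(\partial f)\geq\psi(f)-r$. For small $\eps>0$, set $r'=r-2\eps$. On $V((\tau))$, put
\[
\psi_0\Big(\sum f_p\tau^p\Big)=\min_p\big(\psi(f_p)+pr'\big),\qquad\psi_1=\psi_0\circ\sigma.
\]
For $F\in V[\tau^{\pm1}]$, define
\[
\psi_*(F)=\sup\ \min_\alpha\frac{\psi_0(F_\alpha)+\psi_1(F_\alpha)}2,
\]
where the supremum is over the finite decompositions $F=\sum F_\alpha$ in $V[\tau^{\pm1}]$. Let $\psi^\eps$ be the restriction of $\psi_*$ to $V$.

Three properties follow directly from the definition. The construction is monotone in $\psi$. If $\partial f=0$, then $\psi^\eps(f)\geq\psi(f)$. Finally, an inequality $\psi(\partial_lf)\geq\psi(f)-r_l$ on $V$ passes to $\psi^\eps$, since $\partial_l$ commutes with $\sigma$.

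\begin{lemma}\label{midpoint}
For all sufficiently small $\eps$, the following hold.
\begin{enumerate}
\item The norms $\psi_0$ and $\psi_1$ are diagonal in a common $\C$-basis of $V[\tau^{\pm1}]$. So is $\psi_*$, with the averaged weights.
\item We have $\psi_*(\sum f_p\tau^p)=\min_p(\psi^\eps(f_p)+pr')$.
\item The norms $\psi$ and $\psi^\eps$ are diagonal in a common basis $(e_\alpha)$ of $V$, and $\psi^\eps(e_\alpha)=\psi(e_\alpha)+n_\alpha\eps$. The $n_\alpha$ are integers independent of $\eps$, with $|n_\alpha|<\dim V$ and $\sum n_\alpha=0$. The weights of $\psi^\eps$ lie between the least and the greatest weight of $\psi$.
\item We have $\psi^\eps(\partial f)\geq\psi^\eps(f)-r'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $r>0$, the derivation $\partial$ induces a $\C$-linear nilpotent operator of degree $-r$ on the graded space of $\psi$. Choose a homogeneous Jordan basis, lift the top vector of each chain, and apply $\partial$ to the lifts. We obtain a basis of $V$ in which $\psi$ is diagonal. It consists of chains $e_0,\dots,e_\ell$ with
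\[
\psi(e_p)=\lambda+pr,\qquad\partial e_p=e_{p-1}\ \ (p>0),\qquad\psi(\partial e_0)\geq\lambda-r+\gamma.
\]
Here $\lambda$ and $\ell$ depend on the chain, and $\gamma>0$ is fixed.

Put $E_p=\tau^{-p}e_p$. Over $\C((\tau))$, the norm $\psi_0$ is diagonal in the basis $(E_p)$ and $\psi_1$ is diagonal in the basis $(\sigma^{-1}E_p)$. In both cases the weights are $\lambda+2p\eps$. We have
\[
\sigma^{-1}E_p=E_p'+\sum_{q\geq1}\frac{\tau^q\partial^qe_0}{(p+q)!},\qquad E_p'=\sum_{q=0}^p\frac{E_{p-q}}{q!}.
\]
The value of $\psi_0$ at $\tau^q\partial^qe_0$ is at least $\lambda+\gamma-2q\eps$, and also at least $\min\psi+qr'$. For small $\eps$, it is therefore at least $\lambda+\gamma/2$ for all $q\geq1$.

Let $\psi_1'$ be the norm that is diagonal in the basis $(E_p')$ with weights $\lambda+2p\eps$. It differs from $\psi_0$ by at most $2\eps\dim V$. Hence $\psi_1'(\sigma^{-1}E_p-E_p')>\psi_1'(E_p')$ for small $\eps$. So $\psi_1'$ is also diagonal in the basis $(\sigma^{-1}E_p)$ with the same weights, and $\psi_1=\psi_1'$.

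Identify the $\C$-span of $E_0,\dots,E_\ell$ with the polynomials of degree at most $\ell$ in a variable $x$, by $E_p=x^p/p!$. Then $E_p'=(x+1)^p/p!$, and on this span
\[
\psi_0=\lambda+2\eps\ord_{x=0},\qquad\psi_1=\lambda+2\eps\ord_{x=-1}.
\]
The polynomials $x^p(x+1)^{\ell-p}$ diagonalize both norms, and each has averaged weight $\lambda+\ell\eps$. Multiplying them by the powers of $\tau$ proves (1). It also shows that $\psi_*$ is diagonal in the basis $(\tau^qE_p)$ with weights $\lambda+\ell\eps+qr'$. This gives (2) and
\[
\psi^\eps(e_p)=\lambda+\ell\eps+pr'=\psi(e_p)+(\ell-2p)\eps,
\]
which gives (3). Statement (4) holds with equality at $e_p$ for $p>0$. It holds at $e_0$ because $\gamma>0$, and then on all of $V$ by the Leibniz rule.
\end{proof}

We apply this construction to $\chi$ and to $N$. The functions $N_0$, $N_1$, $N_*$ and $N^\eps$ are superadditive on products. We take $\eps$ so small that Lemma~\ref{midpoint} holds for $\chi$, and for $N$ in the degrees
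\begin{equation}\label{degrees}
\cL,\quad B,\quad H,\quad mH,\quad d_0+qH\ \ (0\leq q\leq m).
\end{equation}

\begin{lemma}\label{valuation}
Let $\mathcal F$ be a finite set of nonzero elements of $R$ with degrees in \eqref{degrees}. Let $f\neq0$ have degree $d=d_0+qH$ with $0\leq q\leq m$, and let $\eta>0$. Then there are a valuation $v$ on $X$ and a linear form $c$ on the lattice of degrees such that the function $u=v+c\circ\deg$ satisfies
\[
u\geq N^\eps\ \text{ on }\mathcal F,\qquad A(v)-c(K_X)+u(f)\leq N^\eps(f)+\eta.
\]
\end{lemma}

\begin{proof}
Write each $f'\in\mathcal F$ as a sum of elements $F\in R[\tau^{\pm1}]$ of the same degree with $\frac12(N_0+N_1)(F)\geq N^\eps(f')$. The degree $d-K_X$ is ample and has positive coefficients. So we can choose finitely many very ample degrees that generate the lattice and span a cone with $d-K_X$ in its interior. Let $(F_\alpha)$ consist of the above summands, bases of $R$ in these degrees, and the product of $\tau^{-1}$ with one of the basis vectors.

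Choose $M$ so large that
\[
b_{\alpha l}=N_l(F_\alpha)+M|\deg F_\alpha|\quad(l=0,1),\qquad C=N^\eps(f)+M(|d|-1)+\eta
\]
are all positive. Decreasing $\eta$ slightly, we may assume that $C$ is rational. Choose rational numbers $b_\alpha\geq\frac12(b_{\alpha0}+b_{\alpha1})$ so close to these averages that
\begin{equation}\label{close}
\tfrac12(b_{\alpha0}+b_{\alpha1})>(1-\eta/C)\,b_\alpha.
\end{equation}
Let $W$ be the normalization of $\operatorname{Spec}\C[\tau,(F_\alpha)]$. For a divisible integer $e$, let $\mathfrak c$ be the ideal generated by the elements $F_\alpha^{e/b_\alpha}$.

The function field of $W$ is $\C(X)(\tau,z_1,\dots,z_4)$, where the $z_l$ are local generators of the four line bundles. The grading defines a torus action on $W$. An invariant valuation centered on $W$ is given by a pair $(u',c')$, where $u'$ is a valuation on $X\times\mathbb{A}^1$ and $c'$ is a linear form on degrees. A rational section $F$ of degree $d$ over $X\times\mathbb{A}^1$ is an $n$-form with values in $d-K_X$. It defines the top form
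\[
\Omega_F=F\wedge\frac{d\tau}\tau\wedge\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_4}{z_4}
\]
on $W$, whose logarithmic order at $(u',c')$ is
\begin{equation}\label{logorder}
A(u')-u'(\tau)+u'(F)+c'(d-K_X).
\end{equation}

We claim that $\Omega_f\notin\cJ(\mathfrak c^{C/e})$. Otherwise, apply Lemma~\ref{summation} and take homogeneous components. We find that $f$ is a finite sum of rational sections $F$ of degree $d$, each of which satisfies
\[
\Omega_F\in\cJ\Big(\prod F_\alpha^{t_\alpha}\Big)\quad\text{for some }t_\alpha\geq0\text{ with }\sum t_\alpha b_\alpha=C.
\]
Testing this on the prime divisors of $X\times(\mathbb{A}^1\setminus0)$, with $c'=0$, shows that $F\in R_d[\tau^{\pm1}]$. For a divisorial valuation $v$ and $l=0,1$, the valuation $(v^l,c_v+M|\cdot|)$ has value at least $b_{\alpha l}>0$ at $F_\alpha$, so it is centered on $W$. Since $c_v(K_X)=A(v)$, Lemma~\ref{translate} and \eqref{logorder} give
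\[
v^l(F)+c_v(d)+M(|d|-1)\geq\sum t_\alpha b_{\alpha l}.
\]
The infimum of $v^l(F)+c_v(d)$ over $v$ is $N_l(F)$. Averaging over $l$ and using \eqref{close}, we obtain $\frac12(N_0+N_1)(F)>N^\eps(f)$ for every summand $F$. This contradicts the definition of $N^\eps(f)$, and the claim follows.

On an equivariant log resolution, we therefore find a nontrivial invariant divisorial valuation $(u',c')$ for which \eqref{logorder}, with $F=f$, is at most $C/e$ times its value on $\mathfrak c$. We check that \eqref{logorder} is positive. The form $c'$ is nonnegative on the chosen very ample degrees, so $c'(d-K_X)\geq0$, with equality only for $c'=0$. Thus \eqref{logorder} is nonnegative, and it can vanish only if $c'=0$ and $u'$ is a positive multiple of $\ord_{\tau=0}$. That valuation is negative on our last generator, so it is not centered on $W$.

Hence the value on $\mathfrak c$ is positive, and we rescale it to be $e$. Then $(u',c')$ has value at least $b_\alpha$ at $F_\alpha$, and \eqref{logorder} is at most $C$. By \eqref{restrict}, the valuation $v=u'|_X$ and the form $c=c'-M|\cdot|$ have the required properties.
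\end{proof}

We now use the fact that $\partial g$ is an $m$-th power. Put $g'=\sigma^{-1}g=g+\tau h^m$. By \eqref{basic},
\begin{equation}\label{bidegree}
N_0(g)\geq0,\quad N_1(g)\geq-2\eps,\qquad N_0(g')\geq-2\eps,\quad N_1(g')\geq0.
\end{equation}
It follows that
\begin{equation}\label{gain}
N^\eps(g)\geq-\eps,\qquad N^\eps(h^m)\geq-\eps-r'=-r+\eps.
\end{equation}

\begin{lemma}\label{division}
For all sufficiently small $\eps$, the following holds for every nonzero $f\in R_{d_0}$. Put $\lambda=N^\eps(f)$. There is $q\in\{1,\dots,m\}$ such that
\[
N^\eps(fh^{q-1})=\lambda-\frac{(q-1)r}m,\qquad N^\eps(fh^q)\geq\lambda-\frac{qr}m+\eps.
\]
Moreover, $fg=h^{m-q}f_1+f_2$ for homogeneous $f_1,f_2\in R$ with
\[
N^\eps(f_1)\geq\lambda+\frac{(m-q)r}m-\eps,\qquad N^\eps(f_2)\geq\lambda.
\]
\end{lemma}

\begin{proof}
Let $F\neq0$ be an element of $R[\tau^{\pm1}]$ with degree in \eqref{degrees}, and let $0\leq q\leq m$. By Lemma~\ref{midpoint},
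\[
N_*(F)-\lambda+\frac{qr}m=\Delta+pr+(p'-2p)\eps.
\]
Here $\Delta$ belongs to a fixed finite set, $p$ is an integer, and $p'$ is a bounded integer. If this number has absolute value at most $2\eps$, then $p$ is bounded. For small $\eps$, independent of $f$ and $F$, this forces $\Delta+pr=0$, and the number lies in $\eps\Z$. We refer to this as integrality.

We have $N^\eps(fh^q)\geq\lambda-qr/m$ for all $q$. Equality holds for $q=0$, and it fails for $q=m$ by \eqref{gain}. Let $q$ be the first value for which it fails. Integrality gives the first assertion.

By Lemma~\ref{midpoint}(1), the graded piece of $N_*$ at a level $\lambda'$ is the direct sum of the images of
\[
\{N_0\geq x,\ N_1\geq2\lambda'-x\},\qquad x\in\R.
\]
We call $(x,2\lambda'-x)$ the bidegree of this summand. Multiplication by $h$ shifts bidegrees by $(-\frac rm,-\frac rm)$. By \eqref{bidegree}, multiplication by $g$ and by $g'$ shifts them by $(0,-2\eps)$ and $(-2\eps,0)$, respectively.

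Write $f=\sum F_x+F_+$ in $R[\tau^{\pm1}]$, where the $F_x$ have distinct bidegrees at level $\lambda$ and $N_*(F_+)>\lambda$. By integrality and \eqref{gain}, we have $N_*(F_+g)\geq\lambda$. The class of $fh^q$ at level $\lambda-qr/m$ is zero. So the class of each $F_xh^q$ is zero, and integrality gives
\[
N_*(\tau F_xh^q)\geq\lambda-\frac{qr}m+\eps+r'=\lambda+\frac{(m-q)r}m-\eps.
\]
Consider the identity
\[
h^{m-q}\cdot\tau F_xh^q=F_xg'-F_xg
\]
at level $\lambda-\eps$. The two terms on the right have different bidegrees. Taking the component in the bidegree of the second term, we find $G_x$ with
\[
N_*(G_x)\geq\lambda+\frac{(m-q)r}m-\eps,\qquad N_*(F_xg-h^{m-q}G_x)>\lambda-\eps.
\]
By integrality, the last value is at least $\lambda$. We now sum over $x$, add $F_+g$, and take the coefficient of $\tau^0$. Lemma~\ref{midpoint}(2) gives the second assertion.
\end{proof}

\begin{lemma}\label{step}
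Let $\mathbf r'$ be obtained from $\mathbf r$ by replacing $r_i$ with $r_i-2\eps$. For all sufficiently small $\eps$, the pair $(\chi^\eps,\mathbf r')$ is a state, and
\[
\Phi(\chi^\eps,\mathbf r')\leq\Phi(\chi,\mathbf r)-\eps.
\]
\end{lemma}

\begin{proof}
The pair is a state by Lemma~\ref{midpoint} and the properties listed before it. Passing to the midpoint preserves the mean weight, and $\sum r_l$ drops by $2\eps$. So it suffices to prove
\begin{equation}\label{goal}
N_{\chi^\eps,\mathbf r'}(f)\leq N^\eps(f)+\eps\qquad\text{for all nonzero }f\in R_{d_0}.
\end{equation}

Take $\lambda,q,f_1,f_2$ from Lemma~\ref{division}. Let $\mathcal F$ consist of the nonzero elements among $f$, $fh^q$, $f_1$, $f_2$, $g$, $h^m$ and the $h_l$, a basis of $R_\cL$ in which $\chi^\eps$ is diagonal, and a basis of $R_B$ defined over $\Bbbk$. Apply Lemma~\ref{valuation} to $fh^{q-1}$, and let $v$, $c$ and $u$ be the result. Define $x$, $\zeta$ and $\xi$ by
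\[
u(f)=\lambda+x\eps,\qquad u(h)=-\frac rm+\zeta\eps,\qquad\xi=x+(q-1)\zeta.
\]
By Lemma~\ref{division} and \eqref{gain},
\begin{equation}\label{ineqs}
0\leq x\leq\xi,\qquad m\zeta\geq1,\qquad\xi+\zeta\geq1,\qquad A(v)-c(K_X)\leq-\xi\eps+\eta.
\end{equation}

We next estimate
\[
w=w_{\mathbf r'}(v)+mc(H)=\min\Big\{u(g),\ mu(h)+r',\ \min_{l\neq i}\big(mu(h_l)+r_l\big)\Big\}.
\]
The last entry is nonnegative, because $N^\eps(h_l)\geq N(h_l)$. The second equals $(m\zeta-2)\eps$, and
\[
2-m\zeta\leq\min\{1,\ m\xi-m+2\}.
\]
For the first entry we have $u(g)\geq-\eps$. The decomposition of $fg$ also gives
\[
-\frac{u(g)}\eps\leq\max\{x,\ 1+x-(m-q)\zeta\}\leq\max\{\xi,\ m\xi-m+2\},
\]
since $1+x-(m-q)\zeta=1+\xi-(m-1)\zeta$ and $\zeta\geq1-\xi$. Altogether,
\[
-w\leq\eps\min\big\{1,\ \max\{\xi,\ m\xi-m+2\}\big\}.
\]

Put $a_m=1-\frac1m$, and recall that $0<a\leq a_m$. If $\xi\geq a_m$, then $-aw\leq a_m\eps\leq\xi\eps$. If $\xi<a_m$, then
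\[
a_m(m\xi-m+2)=\xi-(m-2)(a_m-\xi)\leq\xi,
\]
and again $-aw\leq\xi\eps$. In both cases,
\begin{equation}\label{loss}
-aw\leq\eps\min\{\xi,1\}.
\end{equation}

Finally, the two bases in $\mathcal F$ give $c(\cL)\geq\phi_{\chi^\eps}(v)$ and $c(B)\geq0$. Using $v$ in \eqref{defN}, and then \eqref{ineqs} and \eqref{loss}, we obtain
\begin{align*}
N_{\chi^\eps,\mathbf r'}(f)&\leq u(f)+j\big(A(v)-c(K_X)-aw\big)\\
&\leq\lambda+\xi\eps+j\eps\big(\min\{\xi,1\}-\xi\big)+j\eta\\
&\leq\lambda+\eps+j\eta.
\end{align*}
Letting $\eta$ tend to zero proves \eqref{goal}.
\end{proof}

\begin{proposition}\label{finite}
For every state $(\chi,\mathbf r)$, there is a state $(\chi^\flat,0)$ with $\Phi(\chi^\flat,0)\leq\Phi(\chi,\mathbf r)$.
\end{proposition}

\begin{proof}
The states form a complete metric space for the distance
\[
\sup_{f\neq0}|\chi(f)-\chi'(f)|+\sum_i|r_i-r_i'|,
\]
and $\Phi$ is bounded and continuous. By Ekeland's variational principle (\cite{Eke}), there is a state $z$ with $\Phi(z)\leq\Phi(\chi,\mathbf r)$ such that
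\[
\Phi(z')\geq\Phi(z)-\frac{\operatorname{dist}(z,z')}{\dim R_\cL+3}
\]
for all states $z'$. If some $r_i$ were positive at $z$, Lemmas~\ref{midpoint} and~\ref{step} would lower $\Phi$ by $\eps$ within distance $(\dim R_\cL+2)\eps$. So all $r_i$ vanish at $z$.
\end{proof}

We now let the level vary and complete the proof of Theorem~\ref{thm1}. Let $\mu=\sum\mu_\alpha\delta_{v_\alpha}$ be a divisorial measure with all $\mu_\alpha>0$. The supremum in \eqref{energy} is attained, since $S_L(v,t)-\min t_\alpha$ is bounded above. Choose $t$ with $\min t_\alpha=0$ and
\[
S_L(v,t)=\|\mu\|_L+\sum\mu_\alpha t_\alpha.
\]
The weights of $\chi=\chi_{kL}(v,t)$ lie in $[0,kC_0]$ for some $C_0$ independent of $k$.

The valuation ring of $v_\alpha$ is a localization of a finitely generated $\C$-algebra, and $\partial_i\C\subset\C$. Hence there is $r_0$ such that $v_\alpha(\partial_if)\geq v_\alpha(f)-r_0$ for all $\alpha$, all $i$ and all rational functions $f$. We also take $r_0\geq v_\alpha(D)$ for all $\alpha$. This $r_0$ is independent of $k$. With every $r_i$ equal to $r_0$, the pair $(\chi,\mathbf r)$ is a state, and
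\[
\phi_\chi(v_\alpha)\leq kt_\alpha,\qquad w_{\mathbf r}(v_\alpha)=v_\alpha(D).
\]

Fix a small rational $s>0$, put $L_s=L+s\theta$, and take $j=sk$ with $k$ large and divisible. On $R_{d_0}=H^0(X,kL_s)$ we have $N_{\chi,\mathbf r}\leq\chi_{kL_s}(v,t')$, where $t_\alpha'=t_\alpha+s(A(v_\alpha)-av_\alpha(D))$. By \eqref{energy} and Theorem~\ref{C1},
\begin{equation}\label{upper}
\begin{split}
\limsup_{k\to\infty}\frac{\Phi(\chi,\mathbf r)}k
&\leq\|\mu\|_{L_s}-\|\mu\|_L+s\int\big(A(v)-av(D)\big)\,d\mu\\
&=s\beta_{a,\theta}(\mu)+o(s).
\end{split}
\end{equation}

Let $\chi^\flat$ be given by Proposition~\ref{finite}. On $R_{d_0}$, the norm $N_{\chi^\flat,0}$ is the infimum of $u+\phi_{\chi^\flat}(u)+jA(u)$ over divisorial valuations $u$. Its superlevel sets are intersections of subspaces of a finite-dimensional space. So a finite family $u=(u_\gamma)$ computes it up to an error of $1$. We include the trivial valuation in this family. Put
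\[
p_\gamma=\frac{\phi_{\chi^\flat}(u_\gamma)}k\in[0,C_0],\qquad p_\gamma'=p_\gamma+(s-s^2)A(u_\gamma).
\]
We have $\chi^\flat\leq\chi_{kL}(u,p)$. Apply Lemma~\ref{uniform} to $L$ and to $L_s$, with $\eta=s^2$. For large and divisible $k$, it gives
\[
\frac{\Phi(\chi^\flat,0)}k\geq S_{L_s}(u,p')-S_L(u,p)-3s^2.
\]

Let $(\nu_\gamma)$ be a supergradient of the concave function $S_{L_s}(u,\cdot)$ at $p'$. It is a probability vector, so it defines a divisorial measure $\nu=\sum\nu_\gamma\delta_{u_\gamma}$. By \eqref{energy},
\[
S_{L_s}(u,p')=\|\nu\|_{L_s}+\sum\nu_\gamma p_\gamma',\qquad S_L(u,p)\leq\|\nu\|_L+\sum\nu_\gamma p_\gamma.
\]
In particular, $\|\nu\|_{L_s}\leq C_0$, and so $\|\nu\|_L\leq2C_0$ for small $s$. Theorem~\ref{C1} now gives
\begin{equation}\label{lower}
\begin{split}
\frac{\Phi(\chi^\flat,0)}k&\geq\|\nu\|_{L_s}-\|\nu\|_L+(s-s^2)\int A\,d\nu-3s^2\\
&=(s-s^2)\beta_{0,\theta}(\nu)+o(s),
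\end{split}
\end{equation}
where $o(s)$ is uniform in $k$ and $\nu$. By assumption, $\beta_{0,\theta}(\nu)\geq0$. We compare \eqref{upper} with \eqref{lower}, divide by $s$, and let $s$ tend to zero. The result is $\beta_{a,\theta}(\mu)\geq0$. \qed

\subsection{Proof of Theorem~\ref{thm2}}

Assume that $\beta_{0,\theta}$ is uniformly positive, where $\theta=K_X+aD$. Choose $\delta>0$ such that $K_X+D-\delta L$ is ample. For $0<\lambda<a$, put
\[
a'=\frac{a-\lambda}{1-\lambda},\qquad\theta'=\frac{\theta-\lambda\delta L}{1-\lambda}.
\]
Then $0<a'<a$, and
\[
\theta'-K_X-a'D=\frac\lambda{1-\lambda}(K_X+D-\delta L)
\]
is ample. For small $\lambda$, the class $\theta'$ is close to $\theta$, so $\beta_{0,\theta'}\geq0$ by Theorem~\ref{C1}. Theorem~\ref{thm1} then gives $\beta_{a',\theta'}\geq0$.

Homogeneity gives $\nabla_L\|\mu\|_L=\|\mu\|_L$, and $A(v)\geq v(D)$ because $D$ is smooth. Therefore
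\[
\beta_{a,\theta}(\mu)=(1-\lambda)\beta_{a',\theta'}(\mu)+\lambda\int\big(A(v)-v(D)\big)\,d\mu+\lambda\delta\|\mu\|_L\geq\lambda\delta\|\mu\|_L
\]
for every divisorial measure $\mu$. \qed

\begin{thebibliography}{99}

\bibitem{AHZ} T. Aoi, Y. Hashimoto and K. Zheng, \emph{On uniform log K-stability for constant scalar curvature K\"ahler cone metrics}, arXiv:2110.02518.

\bibitem{ADS} C. Arezzo, A. Della Vedova and Y. Shi, \emph{Constant scalar curvature K\"ahler metrics on ramified Galois coverings}, arXiv:2110.01222.

\bibitem{BBJ} R. Berman, S. Boucksom and M. Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).

\bibitem{BDL} R. Berman, T. Darvas and C. H. Lu, \emph{Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21 (2017).

\bibitem{BlJ} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

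\bibitem{BL} H. Blum and Y. Liu, \emph{Openness of uniform K-stability in families of $\Q$-Fano varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{BLXZ} H. Blum, Y. Liu, C. Xu and Z. Zhuang, \emph{The existence of the K\"ahler--Ricci soliton degeneration}, Forum Math. Pi 11 (2023).

\bibitem{BJ23} S. Boucksom and M. Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}, J. Reine Angew. Math. 805 (2023).

\bibitem{BJ25} S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture for weighted cscK metrics}, arXiv:2509.15016.

\bibitem{Chen} X. Chen, \emph{On the existence of constant scalar curvature K\"ahler metric: a new perspective}, arXiv:1506.06423.

\bibitem{CC} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (II): existence results}, J. Amer. Math. Soc. 34 (2021).

\bibitem{DZ} T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, arXiv:2509.15173.

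\bibitem{DP} R. Dervan and T. S. Papazachariou, \emph{On divisorial stability of finite covers}, arXiv:2306.07151.

\bibitem{Don} S. Donaldson, \emph{K\"ahler metrics with cone singularities along a divisor}, Essays in Mathematics and its Applications, Springer, 2012.

\bibitem{Eke} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974).

\bibitem{JMR} T. Jeffres, R. Mazzeo and Y. Rubinstein, \emph{K\"ahler--Einstein metrics with edge singularities}, Ann. of Math. 183 (2016).

\bibitem{JP} D. Jeong and J. Park, \emph{Conical K\"ahler--Einstein metrics on K-unstable del Pezzo surfaces}, arXiv:2509.08627.

\bibitem{JM} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.

\bibitem{Li} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

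\bibitem{LXZ} Y. Liu, C. Xu and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).

\bibitem{Mus} M. Musta\c{t}\u{a}, \emph{The multiplier ideals of a sum of ideals}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{SW} J. Song and X. Wang, \emph{The greatest Ricci lower bound, conical Einstein metrics and Chern number inequality}, Geom. Topol. 20 (2016).

\bibitem{Sze} G. Sz\'ekelyhidi, \emph{A remark on conical K\"ahler--Einstein metrics}, Math. Res. Lett. 20 (2013).

\bibitem{Tak} S. Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. 128 (2006).

\bibitem{XZ} C. Xu and Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).

\bibitem{Zhe} K. Zheng, \emph{Existence of constant scalar curvature K\"ahler cone metrics, properness and geodesic stability}, Math. Ann. 384 (2022).

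\bibitem{Zhu} Z. Zhuang, \emph{Optimal destabilizing centers and equivariant K-stability}, Invent. Math. 226 (2021).

\end{thebibliography}

\end{document}
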